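# Weak–BV stability for the isentropic Euler equations without a trace hypothesis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kang, Meng, Oh and Vasseur proved that small BV solutions of the subsonic inflow and outflow problems for isentropic gas dynamics are unique and stable among bounded solutions with the strong trace property. We remove this regularity hypothesis. For every $\gamma>1$, small BV solutions are unique and stable among all bounded entropy solutions in the sense of Lions, Perthame and Tadmor, which may be large and contain vacuum. The result covers time-dependent inflow and outflow data, walls, and the Cauchy problem. We prove that every such solution has $L^1$ traces on Lipschitz curves, and that these weaker traces suffice to construct shifts.

## 1. Introduction

### 1.1. Setting

On $\Omega=(0,\infty)$ or $\Omega=\mathbb R$ we consider
$$U_t+F(U)_x=0,\qquad U=(\rho,m),\quad m=\rho u,\quad F(U)=(m,\rho u^2+p),\quad p=\rho^\gamma,\quad\gamma>1.\tag{1.1}$$
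Put
$$\theta=\tfrac{\gamma-1}2,\qquad c=\sqrt\gamma\,\rho^\theta,\qquad \lambda_{1,2}=u\mp c,\qquad z=u-c/\theta,\qquad w=u+c/\theta .$$
Fix any $M>0$. Let $\mathcal K$ be the compact convex set consisting of the vacuum and the states with $-M\le z<w\le M$.

The weak entropy pairs [LPT] are $\eta_g=\int g\chi\,d\xi$ and $q_g=\int g\psi\,d\xi$, where
$$\chi(\xi;U)=N\,[(w-\xi)(\xi-z)]^\lambda\,\mathbf 1_{z<\xi<w},\qquad \psi=(\theta\xi+(1-\theta)u)\chi,\qquad \lambda=\frac{3-\gamma}{2(\gamma-1)}>-\frac12 .$$
The constant $N$ is chosen so that $\int\chi\,d\xi=\rho$. The choice $g=\xi^2/2$ gives the energy pair $(\eta,q)$.

A *dissipative solution* is a weak solution $U:(0,\infty)\times\Omega\to\mathcal K$ with initial datum $U_0$ such that
$$\iint\big(\eta(U)\varphi_t+q(U)\varphi_x\big)+\int\eta(U_0)\varphi(0,\cdot)\ge0\qquad\text{for } 0\le\varphi\in C_c^\infty([0,\infty)\times\Omega).$$
We use the representative that is weakly continuous in time. It is an *entropy solution* if also
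$$\mu_g:=-\eta_g(U)_t-q_g(U)_x\ge0\quad\text{in }(0,\infty)\times\Omega\quad\text{for all smooth convex }g.\tag{1.2}$$
This is the class in which compensated compactness solves the Cauchy problem for bounded data [Di, LPT, LPS].

We say that $U$ has *$L^1$ traces* on a Lipschitz curve $h:[t_1,t_2]\to\Omega$, $t_1>0$, if there are functions $U_\pm$ with
$$\lim_{r\downarrow0}\frac1r\int_0^r\!\int_{t_1}^{t_2}|U(t,h(t)\pm y)-U_\pm(t)|\,dt\,dy=0.\tag{1.3}$$
The phrase "$U$ has $L^1$ traces" refers to all such curves. On the half-line it includes the right trace $U(t,0+)$ on $h\equiv0$. The *strong trace property* of Leger and Vasseur [LV] is the stronger requirement
$$\int\sup_{0<y<r}|U(t,h(t)\pm y)-U_\pm(t)|\,dt\to0 .$$

### 1.2. Previous results

Chen, Krupa and Vasseur [CKV] proved that small BV solutions on $\mathbb R$ are unique among dissipative solutions with the strong trace property. Chen, Faile and Krupa [CFK] added a Hölder-$\frac12$ estimate in $L^2$. Kang, Meng, Oh and Vasseur [KMOV, Theorem 1.1] extended it to the subsonic inflow and outflow problems with constant boundary data:
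$$\|U(\tau)-V(\tau)\|_{L^2(0,R)}\le C_{R,T}\,\|U_0-V_0\|_{L^2(0,R+\Lambda\tau)}^{1/2},\qquad\tau\le T.\tag{1.4}$$
Here too $U$ must have the strong trace property. Stability in a different class, that of inviscid limits of Navier–Stokes solutions, is studied in [CKaV, MV].

The strong trace property is not known for entropy solutions. Golding [Go] obtained weaker traces for $\gamma=3$. Talamini [Ta] obtained blow-up traces for strictly hyperbolic, genuinely nonlinear $2\times2$ systems, and $L^1$ traces when $\sup\lambda_1<\inf\lambda_2$. His hypotheses exclude vacuum.

Golding asked whether such weaker traces suffice for uniqueness, and Krupa [Kr] lists this as open. Krupa also shows that, for a pressure law that is not genuinely nonlinear, uniqueness fails if one keeps only the energy inequality and assumes no traces.

### 1.3. New results

**Theorem 1.** *For every $\gamma>1$, every entropy solution has $L^1$ traces. More precisely, the inner integral in (1.3) tends to $0$ as $y\downarrow0$ outside a null set.*

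Fix a subsonic state $\bar U\in\operatorname{int}\mathcal K$, so that $|\bar u|<c(\bar\rho)$. We use the boundary sets of [KMOV], and also allow vacuum at an outflow boundary or wall.

* **Inflow** ($\bar u>0$). Put $b(U)=m$. For $\beta>0$ let $\mathcal B(\beta)=\{U\in\mathcal K: m=\beta,\ u\le c\}$.
* **Outflow or wall** ($\bar u\le0$). Put $b(U)=u$. For $\beta\le0$ let $\mathcal B(\beta)$ consist of the $U\in\mathcal K$ satisfying one of the following:
  1. $u=\beta$ or $\rho=0$;
  2. $\beta\le u\le-c$;
  3. $U$ is the right state of an admissible 2-shock of speed $\le0$ whose left state has velocity $\beta$.

Consider data $V_0(x)$ and $\beta(t)$, with $\beta\le0$ if $\bar u\le 0$, such that
$$\|V_0-\bar U\|_\infty+TV(V_0)+\|\beta-b(\bar U)\|_\infty+TV(\beta)\le\varepsilon.\tag{1.5}$$
Let $V$ be the front-tracking solution with $V(0)=V_0$ and $b(V(t,0+))=\beta(t)$; see (S) below.

**Theorem 2.** *There are $\varepsilon,\Lambda,C>0$, depending only on $\gamma,M,\bar U$, with the following property. Assume (1.5). Let $U$ be any entropy solution on the half-line, or more generally any dissipative solution with $L^1$ traces. For $R,\tau>0$ put*
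$$\delta^2=\|U_0-V_0\|^2_{L^2(0,R+\Lambda\tau)}+\int_0^\tau\operatorname{dist}\big(U(t,0+),\mathcal B(\beta(t))\big)\,dt .$$
*Then*
$$\|U(\tau)-V(\tau)\|_{L^1(0,R)}\le C\sqrt{R+\tau}\;\delta,\qquad \|U(\tau)-V(\tau)\|_{L^2(0,R)}\le C\big(\delta+\tau^{1/4}\delta^{1/2}\big).$$
*In particular, $V$ is the only bounded entropy solution with datum $V_0$ and trace in $\mathcal B(\beta(t))$ that takes values in $\mathcal K$.*

*The same holds on $\mathbb R$ for every $\bar U\in\operatorname{int}\mathcal K$, with symmetric intervals and no boundary term.*

Theorem 2 contains (1.4), because the strong trace property implies (1.3). The main gain is that no regularity at all is required of entropy solutions. In addition, the boundary data may depend on time, $U$ need not satisfy the boundary condition exactly, and the dependence on $R$ and $\tau$ is explicit.

On $\mathbb R$ it follows that, for small BV data, the entropy solutions given by compensated compactness coincide with the front-tracking solution. Any $\mathcal K$-valued approximation scheme that is precompact in $L^1_{loc}$, and whose limits are entropy solutions, therefore converges to $V$ without any BV estimate.

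We do not prove the strong trace property itself, and we make no claim about dissipative solutions without traces.

### 1.4. Quoted results

Besides classical facts on Riemann problems and Glimm's interaction estimates [B], we use three published results.

**(C) Compactness** [Di, LPT, LPS]. A sequence of $\mathcal K$-valued functions satisfying (1.2) on an open set is precompact in $L^1_{loc}$ of that set.

**(D) Fractional Laplacians** [Dy]. For $0<\lambda<1$ and $|y|<1$,
$$(-\partial_y^2)^\lambda(1-y^2)_+^\lambda=\Gamma(2\lambda+1),\qquad(-\partial_y^2)^\lambda\big[y(1-y^2)_+^\lambda\big]=\Gamma(2\lambda+2)\,y .$$

**(S) Small BV theory** ([AC], see also [CG]; [BC] on $\mathbb R$). Our boundary is noncharacteristic, and $\nabla b\cdot r_2\ne0$ for the second eigenvector $r_2$. There are therefore evolution operators $P^\beta_{t,t'}$ whose domains contain all functions in $\bar U+L^1$ of sufficiently small variation. They obey the composition law, are Lipschitz in time, have finite propagation speed, and satisfy
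$$\|P^\beta_{t,t'}W-P^{\tilde\beta}_{t,t'}\tilde W\|_{L^1}\le C\big(\|W-\tilde W\|_{L^1}+\|\beta-\tilde\beta\|_{L^1}\big).$$
For piecewise constant data they agree, for short times, with the glued Riemann solutions. The trajectory $V(t)=P^\beta_{0,t}V_0$ is an entropy solution of small variation, and $b(V(t,0+))=\beta(t)$ a.e. Finite propagation speed defines $V$ for all data satisfying (1.5).

## 2. Proof of Theorem 1

We use the blow-up strategy of Vasseur [Va]. Potentials of kinetic fields on a half-plane also appear in [Ta], and fractional derivatives of $\chi$ appear in [LPS]. The new point is a Hilbert norm whose square, evaluated on the kinetic flux, equals a *linear* functional of that flux. We show that weak traces inherit this identity, which forces strong convergence.

### 2.1. A Hilbert space

Let $A=(N\Gamma(2\lambda+1))^{-1}(-\partial_\xi^2)^\lambda$. Let $\mathcal H$ consist of the elements of $H^\lambda(\mathbb R)$ supported in $[-M,M]$, with norm $\|f\|^2=\langle Af,f\rangle$ defined by Plancherel's formula. Since $\lambda>-\frac12$ and supports are bounded, this norm is equivalent to the $H^\lambda$ norm.

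**Lemma 2.1.** *The maps $\chi,\psi:\mathcal K\to\mathcal H$ are continuous, and*
$$A\chi=1,\qquad A\psi=\xi\qquad\text{on }(z,w),\tag{2.1}$$
$$\|\psi-v\chi\|^2=\langle\psi-v\chi,\xi-v\rangle\qquad(v\in\mathbb R).\tag{2.2}$$

*Proof.* After pairing with a function in $C_c^\infty(-1,1)$, both sides of each identity in (D) are holomorphic in $\operatorname{Re}\lambda>-\frac12$. So (D) holds for all $\lambda>-\frac12$. With $y=\theta(\xi-u)/c$ we have
$$\chi=N(c/\theta)^{2\lambda}(1-y^2)_+^\lambda,\qquad \psi=(u+cy)\chi .$$
Since $2\lambda+1=1/\theta$, scaling gives (2.1).

The Fourier transforms of the two profiles decay with exponent $-\lambda-1$, so $\chi,\psi\in\mathcal H$. By dilation and mollification, they are limits in $\mathcal H$ of functions in $C_c^\infty(z,w)$. Hence (2.1) gives (2.2), as well as $\|\chi\|^2=\rho$ and $\|\psi\|^2=\rho u^2+p$. The last two identities give continuity at vacuum. Elsewhere it follows from the continuity of translations and dilations. ∎

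### 2.2. Two potentials

Write $Q_n=(-n,n)\times(0,n)$ in the $(t,x)$ plane.

**Lemma 2.2.** *Let $\Phi\in W^{1,1}_{loc}(\mathbb R^2)$ and let $\Psi$ be Lipschitz. Suppose that $\Phi=-jt$ and $\Psi=-kt$ for $x<0$, with constants $j\neq0$ and $k$. Suppose also that $|\Phi_t|\le C_0\Phi_x$ for $x>0$. Put $\Theta=j\Psi-k\Phi$ and $J=\Phi_x\Psi_t-\Phi_t\Psi_x$. Then, for $n,n'>0$,*
$$\iint_{Q_n\cap\{|\Phi|\le n'\}}\Phi_x|\Theta|\le2n|j|\iint_{Q_L}|J|,\qquad L=(1+C_0)\Big(n+\frac{2n'}{|j|}\Big).$$

*Proof.* Reversing time if necessary, assume $j>0$. Take a cutoff $0\le f\le1$, equal to $1$ on $[-n',n']$ and supported in $[-2n',2n']$. Put $Z=f(\Phi)|\Theta|$. Then
$$(Z\Phi_x)_t-(Z\Phi_t)_x\le j|J|\quad\text{in }\mathcal D'(\mathbb R^2).$$
For smooth $\Phi$ this follows from the chain rule, because the terms from differentiating $Z$ with respect to $\Phi$ cancel. The general case follows by approximating $\Phi$ in $W^{1,1}_{loc}$ and a.e., since $Z$ stays locally bounded.

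For $x<0$ we have $Z=J=0$. Since $\Phi\ge-jt$, we also have $Z=0$ for $t<-2n'/j$. The density $Z\Phi_x$ is nonnegative, and its flux is at most $C_0Z\Phi_x$ in absolute value. Integration over a backward cone therefore gives
$$\int_0^nZ\Phi_x\,dx\le j\iint_{Q_L}|J|\qquad\text{for a.e. } t<n .$$
Integrate over $|t|<n$. ∎

### 2.3. The half-plane problem

**Proposition 2.3.** *Let $U:\{x>0\}\to\mathcal K$ be measurable and let $j\in\mathcal H$. Suppose that, for each smooth $g$, the field equal to $(\eta_g(U),q_g(U))$ for $x>0$ and to $(0,\langle j,g\rangle)$ for $x<0$ is divergence free on $\mathbb R^2$. Then $\|j\|^2=\langle j,\xi\rangle$.*

*Proof.* There is a Lipschitz potential $\Phi:\mathbb R^2\to\mathcal H$ with $\Phi=-jt$ for $x\le0$, and $\Phi_x=\chi(U)$, $\Phi_t=-\psi(U)$ for $x>0$. Since $\|\Phi+jt\|\le C|x|$,
$$j=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T\!\int_0^1\psi(U)\,dx\,dt\quad\text{in }\mathcal H.\tag{2.3}$$
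Define the following distributions in $\xi$:
$$\omega=1-A\chi,\qquad\zeta=\xi-A\psi,\qquad k=\xi-Aj,\qquad\Psi=x_+-\xi t-A\Phi .$$
Then $\Psi=-kt$ for $x\le0$, and $\Psi_x=\omega(U)$, $\Psi_t=-\zeta(U)$ for $x>0$. By (2.1), $\omega$ and $\zeta$ vanish on $(z,w)$. Also $|\psi|\le C_0\chi$ with $C_0=(1+\theta)M$. We must show that $\langle k,j\rangle=0$.

**The case $\lambda\le0$.** Here $A$ is a positive multiple of the identity, or convolution with a positive multiple of $|\xi|^{-1-2\lambda}$. The function $A\chi$ equals $1$ on $(z,w)$, is at most $1$ at the endpoints by Fatou's lemma, and decreases away from this interval. Thus $0\le A\chi\le1$ and $|A\psi|\le C_0$.

By scaling, $\chi(U)$ is uniformly bounded in $L^P$, where $P=1/(2|\lambda|)\in(1,\infty]$. So (2.3) gives $j\in L^P$ and $k\in L^\infty_{loc}$.

For a.e. $\xi$ with $j(\xi)\ne0$, Lemma 2.2 applies to $\Phi(\xi;\cdot)$ and $\Psi(\xi;\cdot)$, with $J=\psi\omega-\chi\zeta=0$. Hence $\Theta=0$ a.e. on the set $\{(t,x):\chi(\xi;U)>0\}$. This set has positive measure by (2.3). Almost everywhere on it,
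$$0=\Theta_x=j\omega-k\chi=-k\chi,$$
so $k(\xi)=0$. Thus $jk=0$ a.e. Mollifying $j$ shows that $\int jk\,d\xi=\langle j,\xi\rangle-\|j\|^2$, which finishes this case.

**The case $\lambda>0$.** Now $\chi,\psi,j$ are uniformly bounded functions, and $\omega,\zeta,k$ are uniformly bounded in $H^{-\lambda}_{loc}$.

*Step 1: mollification.* Let a superscript $r$ denote convolution in $\xi$ with an even mollifier supported in $[-r,r]$. The functions $\omega^r,\zeta^r,k^r$ are $O(r^{-\lambda})$ in $L^2(-M,M)$.

The function $J^r=\psi\omega^r-\chi\zeta^r$ is supported within distance $r$ of $\{z,w\}$, where $\chi\le Cr^\lambda$. By Cauchy–Schwarz,
$$\int|J^r|\,d\xi\le Cr^{\lambda+1/2}r^{-\lambda}=Cr^{1/2}\quad\text{uniformly in }U\in\mathcal K.\tag{2.4}$$

Put $\Theta^r=j\Psi^r-k^r\Phi$ and fix $n$. On $Q_n$, the function $\Phi$ is bounded uniformly in $\xi$. For a.e. $\xi$ with $j(\xi)\neq0$, Lemma 2.2 applied to $\Phi$ and $\Psi^r$ gives
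$$\iint_{Q_n}\chi\,|j\Theta^r|\le C_n\,j^2\iint_{Q_{C_n/|j|}}|J^r| .$$
Integrate over a dyadic set $\{\xi:d/2<|j(\xi)|\le d\}$. The factor $d^2$ compensates the area of $Q_{2C_n/d}$, so (2.4) bounds the result by $C_n'r^{1/2}$.

The set $\{|j|>r^{\lambda+1}\}$ is covered by $O(|\log r|)$ dyadic sets. Its complement contributes $O(r)$, because $\Theta^r=O(r^{-\lambda})$ in $L^2(-M,M)$ on $Q_n$. Therefore
$$\int\!\iint_{Q_n}\chi\,|j\Theta^r|\,dx\,dt\,d\xi\to0\qquad(r\to0).\tag{2.5}$$

*Step 2: local vanishing of $jk$.* For an open interval $Y$ with rational endpoints, let $E_Y=\{(t,x):\overline Y\subset(z,w)\}$. Let $O$ be the union of the $Y$ with $|E_Y|>0$. Then $(z,w)\subset O$ for a.e. $(t,x)$.

Fix such a $Y$ and $\phi\in C_c^\infty(Y)$. Since $H^\lambda\cap L^\infty$ is an algebra, the quantity
$$\pi_\phi(U)=\langle\omega(U),\phi j^2\rangle-\langle k,\phi j\chi(U)\rangle$$
is well defined and bounded on $\mathcal K$. For a.e. $t$ we have $\Theta^r=\int_0^x(j\omega^r-k^r\chi)\,dy$. Dominated convergence then gives
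$$\int\phi j\Theta^r\,d\xi\longrightarrow\int_0^x\pi_\phi(U(t,y))\,dy .$$
On $E_Y$, the function $\chi$ is bounded below on $\operatorname{supp}\phi$. By (2.5), the limit vanishes a.e. on $E_Y$, and hence so does its $x$-derivative $\pi_\phi(U)$. The first term of $\pi_\phi(U)$ is zero on $E_Y$. Thus $\langle k,\phi j\chi(U)\rangle=0$ a.e. on $E_Y$.

Choose a point of $E_Y$ where this holds for a countable dense family of $\phi$. At that point $\chi(U)$ is smooth and positive on $\overline Y$. It follows that $\langle k,\phi j\rangle=0$ for all $\phi\in C_c^\infty(Y)$. By a partition of unity, this holds for all $\phi\in C_c^\infty(O)$.

*Step 3: removing the cutoff.* Choose $\phi_n\in C_c^\infty(O)$ with $0\le\phi_n\le1$, $\phi_n\to1$ on $O$, and $|\phi_n^{(i)}|\le C_i\operatorname{dist}(\xi,O^c)^{-i}$. If $(z,w)\subset O$, then
$$|\partial_\xi^i(\phi_n\psi(U))|\le C_i\operatorname{dist}(\xi,\{z,w\})^{\lambda-i}\quad\text{on }(z,w).$$
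Split $\phi_n\psi(U)$ smoothly into pieces on which this distance is comparable to $2^{-l}$. Each piece has $H^\lambda$ norm $O(2^{-l/2})$, so $\|\phi_n\psi(U)\|\le C$.

By (2.3), $\|\phi_nj\|\le C$ and $j=0$ a.e. outside $O$. Thus $\phi_nj\rightharpoonup j$ in $\mathcal H$, and Step 2 gives $\langle k,j\rangle=0$. ∎

### 2.4. Conclusion

By the symmetry $(x,u)\mapsto(-x,-u)$, it suffices to treat right traces. Consider a thin strip $\{t_1<t<t_2,\ 0<x-h(t)<y_0\}$.

The measure $\mu=\mu_{\xi^2/2}$ is finite on this strip, as one sees by testing with cutoffs whose gradients are bounded in $L^1$. Only the values of $g$ on $[-M,M]$ matter, so we may take $g\in C_c^\infty(\mathbb R)$. Applying (1.2) to $\|g''\|_\infty\xi^2/2\pm g$ gives $|\mu_g|\le\|g''\|_\infty\,\mu$.

Put $j_y(t)=(\psi-\dot h(t)\chi)(U(t,h(t)+y))$. In the coordinates $(t,y)$,
$$\partial_t\eta_g+\partial_y\langle j_y,g\rangle=-\mu_g .$$
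So $y\mapsto\int\alpha(t)\langle j_y(t),g\rangle dt$ is BV up to $y=0$ for each test function $\alpha$. By boundedness and separability, $j_y\rightharpoonup j$ in $L^2(t_1,t_2;\mathcal H)$ as $y\downarrow0$ outside a null set. For test functions $\varphi$ supported near the curve,
$$\iint_{x>h}(\eta_g\varphi_t+q_g\varphi_x)+\int\langle j(t),g\rangle\varphi(t,h(t))\,dt=\int_{x>h}\varphi\,d\mu_g.\tag{2.6}$$

Almost every $t_0$ is a Lebesgue point of $j$ and $\dot h$, and satisfies
$$\mu\big(B_r(t_0,h(t_0))\cap\{x>h\}\big)=o(r).$$
The last property is the density theorem for a finite measure that gives no mass to the curve.

For such $t_0$, by (C), a subsequence of $U(t_0+rt,h(t_0)+rx)$ converges in $L^1_{loc}(\{x>vt\})$, where $v=\dot h(t_0)$. Pass to the limit in the rescaled identity (2.6). Then make the Galilean change $(x,u,\xi)\mapsto(x-vt,u-v,\xi-v)$, enlarging $M$. The limit satisfies the hypothesis of Proposition 2.3. Hence
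$$\|j(t)\|^2=\langle j(t),\xi-\dot h(t)\rangle\quad\text{for a.e. }t .$$
Together with (2.2), this gives
$$\int\|j_y\|^2dt=\int\langle j_y,\xi-\dot h\rangle\,dt\longrightarrow\int\langle j,\xi-\dot h\rangle\,dt=\int\|j\|^2dt .$$
Thus $j_y\to j$ strongly.

The map $(U,v)\mapsto(\psi(U)-v\chi(U),v)$ is continuous. It is injective, because the support of the first component determines $U$. On compact sets it therefore has closed image and continuous inverse. So $U(t,h(t)+y)$ converges in measure, and hence in $L^1$. Theorem 1 is proved. ∎

## 3. Shifts from $L^1$ traces

Shifts are usually obtained as limits of solutions of regularized ODEs. That argument compares traces on different curves, which is where the supremum in the strong trace property is needed. The next lemma avoids the comparison and uses no PDE.

Let $I$ be a compact interval with interior $I^\circ$. An *$I$-curve* is a Lipschitz function $h$ with $\dot h\in I$ a.e.

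**Lemma 3.1.** *Let $U:(0,\infty)\times\mathbb R\to\mathcal K$ have $L^1$ traces on every $I$-curve. Let $f:\mathcal K^2\times I\to[0,\infty)$ be continuous. Suppose that along every $I$-curve, at almost every time, the triple $(U_-,U_+,v_0)$ with $v_0=\dot h$ satisfies one of the following:*

* (a) $v_0\in I^\circ$ *and* $f(U_-,U_+,v_0)=0$;
* (b) $f(U_-,U_-,v)=0$ *for some $v\in I^\circ$ with* $v<v_0$;
* (c) $f(U_+,U_+,v)=0$ *for some $v\in I^\circ$ with* $v>v_0$.

*Then, for all $x_0$ and $0\le t_0<T$, there are $I$-curves starting at $(t_0,x_0)$ whose cost $\int_{t_0}^Tf(U_-,U_+,\dot h)\,dt$ is arbitrarily small.*

*Proof.* Fix $\epsilon>0$. Call an $I$-curve *cheap* if its cost is at most $\epsilon$ times its duration. Let $\mathcal G_n$ be the interior of the set of starting points of cheap curves with duration in $[1/n,1]$. Put $\mathcal G=\bigcup_n\mathcal G_n$.

*Step 1: almost every point of every $I$-curve $h$ lies in $\mathcal G$.* By (1.3) and the continuity of translations in $L^1$, there is a sequence $r\to0$ with the following property. For a.e. $t$, the functions $(t',x')\mapsto U(t+rt',h(t)+rx')$ converge in $L^1_{loc}$ to the function equal to $U_\pm(t)$ on $\{\pm(x'-\dot h(t)t')>0\}$.

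Take such a $t$ at which the hypothesis holds and which is a Lebesgue point of the cost density of $h$. Fix a small $\vartheta>0$. We find an $I$-curve on $[t+\vartheta r,t+r]$ of cost $o(r)$ whose initial point is reached from $(t,h(t))$ by a segment with slope in $I^\circ$.

In case (a), take $h$ itself. In case (b), consider the segments
$$t'\mapsto h(t)+v(t'-t)-y,\qquad0<y<\vartheta^2r .$$
For a.e. $y$, both traces on the segment equal the restriction of $U$, by Lebesgue's differentiation theorem. After rescaling, these segments lie where the limit is $U_-(t)$. Their mean cost is therefore $o(r)$, so one of them has cost $o(r)$. The connecting slope is within $\vartheta$ of $v$. Case (c) is symmetric.

Since the connecting slope is interior, the same initial point can be reached from every point sufficiently close to $(t,h(t))$. The resulting curves have duration between $r/2$ and $2r$, and cost at most $2\vartheta r\max f+o(r)$. They are cheap when $\vartheta$, and then $r$, is small.

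*Step 2: a uniform version.* Let $\Delta$ be the compact triangle swept out by $I$-curves from $(t_0,x_0)$ up to time $T$. Let $\Sigma=\Delta\setminus\mathcal G$, a compact set. We claim that, for some $r>0$, each of these curves spends time at most $\epsilon$ within distance $2r$ of $\Sigma$.

Otherwise, Arzelà–Ascoli gives an $I$-curve that spends time at least $\epsilon$ in every neighbourhood of $\Sigma$, and hence in $\Sigma$. This contradicts Step 1. (This compactness argument is familiar from the study of null sets in [ACP].)

*Step 3: construction.* The points of $\Delta$ at distance at least $r$ from $\Sigma$ form a compact subset of $\mathcal G$, so they lie in a single $\mathcal G_n$. From such a point, follow a cheap curve with duration in $[1/n,1]$. From any other point, follow a segment of length $r$ with slope in $I$.

We pass time $T$ after finitely many steps. By Step 2, the cost up to time $T$ is at most $\epsilon(T-t_0+1)+\epsilon\max f$. ∎

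## 4. Pointwise inequalities

For a non-vacuum state $B$, put
$$\eta(U|B)=\eta(U)-\eta(B)-\nabla\eta(B)(U-B),$$
$$q(U;B)=q(U)-q(B)-\nabla\eta(B)(F(U)-F(B)),$$
and $E_v(U;B)=q(U;B)-v\eta(U|B)$. Direct computation gives
$$q(U;B)=u\,\eta(U|B)+(p-p_B)(u-u_B),\tag{4.1}$$
$$\nabla_BE_v(U;B)=-\nabla^2\eta(B)\big(F(U)-F(B)-v(U-B)\big).\tag{4.2}$$

Call $(U_-,U_+,v)$ *entropic* if
$$F(U_+)-F(U_-)=v(U_+-U_-),\qquad q(U_+)-q(U_-)\le v(\eta(U_+)-\eta(U_-)).$$
Such a triple satisfies
$$E_v(U_+;B)\le E_v(U_-;B)\quad\text{for every }B.\tag{4.3}$$
For a dissipative solution with $L^1$ traces, $(U_-,U_+,\dot h)$ is entropic a.e. on every Lipschitz curve. This follows by testing with cutoffs that concentrate on the curve.

The first lemma is essentially from [KMOV]. We give a shorter proof.

**Lemma 4.1 (boundary).** *If $B$ is subsonic, $b(B)=\beta$ and $U\in\mathcal B(\beta)$, then $q(U;B)\le0$.*

*Proof.* For inflow, along the line $m=\beta$ we have $\partial_\rho q(U;B)=(u-u_B)(c^2-u^2)$. On the interval of densities where $u\le c$, the maximum is therefore attained at $U=B$, and it is $0$.

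For outflow or a wall, case 1 follows from (4.1), where the vacuum may be assigned velocity $\beta$. In case 2, $c\le|\beta|<c_B$, so $p<p_B$, and both terms of (4.1) are nonpositive. In case 3, let $U_*$ be the left state and $v$ the shock speed. Then $\beta<v\le0$, and (4.3) and (4.1) give
$$q(U;B)\le(\beta-v)\eta(U_*|B)+v\,\eta(U|B)\le0.\qquad∎$$

We parametrize wave curves by arclength in the metric $\nabla^2\eta$. Consider a wave of strength $\sigma>0$ with left state $B^-$ and right state $B^+$, both near $\bar U$. For a constant $\kappa$ chosen below, set
$$(a^-,a^+)=\begin{cases}(1+\kappa\sigma,\,1)&\text{for a 1-shock},\\(1,\,1+\kappa\sigma)&\text{for a 2-shock},\\(1,1)&\text{for a rarefaction},\end{cases}$$
$$D(U_-,U_+,v)=a^+E_v(U_+;B^+)-a^-E_v(U_-;B^-).$$
The *nominal speed* $v_*$ is the Rankine–Hugoniot speed for a shock, and $\lambda_i(B^+)$ for an $i$-rarefaction.

**Lemma 4.2 (rarefactions; compare [CKV]).** *For a rarefaction, $D(U_-,U_+,v_*)\le C\sigma^2$ whenever $U_\pm\in\mathcal K$ and $(U_-,U_+,v_*)$ is entropic.*

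*Proof.* By (4.3), it suffices to take $U_+=U_-=U$. Integrate (4.2) along the rarefaction curve $B(s)$, using
$$F(U)-F(B)-v_*(U-B)=(0,\Xi)+(DF(B)-v_*)(U-B).$$
Here $\Xi\ge0$, by convexity of $m^2/\rho+p$. The vector $\nabla^2\eta(B)B'$ is a left eigenvector of $DF(B)$, so the second term contributes $O(\sigma^2)$. The second component of this vector is $u_B'>0$, so the first term contributes a nonpositive amount. ∎

The next lemma is a pointwise form of the $a$-contraction estimates of [KV, GKV, CFK]. We prove it directly, with vacuum allowed.

**Lemma 4.3 (shocks).** *There are $\kappa,K>0$ and compact intervals $I_1\subset(-\infty,0)$, $I_2\subset(0,\infty)$, with $\lambda_i(\bar U)\in I_i^\circ$, such that the following holds for every $i$-shock sufficiently close to $\bar U$. The function*
$$f=\big(D+K\sigma(v-v_*)^2\big)_+$$
*satisfies one of (a), (b), (c), with $I=I_i$, at every entropic triple in $\mathcal K^2\times I_i$.*

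*Proof.* By symmetry we treat $i=1$. We choose $\kappa$ large first, and then take the neighbourhood of $\bar U$ small.

Put $B=B^-$. Let $r_1,r_2$ be eigenvectors of $DF(B)$, orthonormal for $\nabla^2\eta(B)$, with $G:=-\nabla\lambda_1(B)\cdot r_1>0$. Write $U-B=X=X_1r_1+X_2r_2$, and set
$$\Pi=\{U:(\kappa X_1+1)^2+(\kappa X_2)^2\le16/9\}.$$
Let $S(U,s)$ be the 1-Hugoniot curve through $U$, oriented so that its speed $v(U,s)$ is strictly decreasing. Then $B^+=S(B,\sigma)$, and
$$\lambda_1(B)-v(U,s)=G(X_1+s/2)+O(|X_2|+|X|^2+s^2).\tag{4.4}$$
Let $\mathcal D(U,s)=q(U)-q(S)-v(\eta(U)-\eta(S))$ be the energy dissipation of this jump. Differentiating the Rankine–Hugoniot relation gives Lax's formula
$$\partial_s\mathcal D=-\partial_sv\;\eta(U|S)=\tfrac G4s^2\big(1+O(|X|+|s|)\big).\tag{4.5}$$
In particular, $\mathcal D$ is strictly increasing in $s$.

*Step 1: for $U\in\Pi$ and $s\ge0$ with $S(U,s)\in\mathcal K$,*
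$$D\big(U,S(U,s),v(U,s)\big)\le-c_0\,\sigma\,(v(U,s)-v_*)^2.\tag{4.6}$$

First let $s$ be small. Put $d=s-\sigma\ge-\sigma$, $v=v(U,\sigma+d)$, $\varsigma=|X|+|d|+\sigma$, and
$$\mathcal R=|X_2||X|+(\varsigma+\kappa\sigma)(|X|^2+d^2)+\kappa\varsigma X_2^2 .$$
The implied constants below do not depend on $\kappa$, because $\kappa|X|\le C$ on $\Pi$. We have $-D=H+\kappa\sigma E_v(U;B)$, where
$$\begin{aligned}H(X,d,\sigma)&=E_v(U;B)-E_v\big(S(U,\sigma+d);S(B,\sigma)\big)\\&=\mathcal D(U,\sigma+d)+E_v(U;B)-E_v\big(U;S(B,\sigma)\big).\end{aligned}$$
The first expression shows that the smooth function $H$ vanishes to second order at $(X,d)=0$, for every $\sigma$. The second shows that $H(X,d,0)=\mathcal D(U,d)$. Hence
$$H=\mathcal D(U,d)+\sigma\,\partial_\sigma H(X,d,0)+O\big(\sigma^2(|X|^2+d^2)\big).$$
Using (4.2), (4.4), (4.5) and the identity $\nabla^2\eta\,r_1\cdot D^2F(r_1,r_1)=-G$ at $B$, we get
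$$\begin{aligned}\partial_\sigma H(X,d,0)&=\partial_s\mathcal D(U,d)+\nabla^2\eta(B)r_1\cdot\big(F(U)-F(B)-v(U,d)X\big)\\&=G\big(\tfrac14d^2+\tfrac12X_1^2+\tfrac12X_1d\big)+O(\mathcal R).\end{aligned}$$
Since $d\ge-\sigma$, (4.5) also gives $\mathcal D(U,d)\ge-\sigma d^2(G/12+C\varsigma)$.

Next, the gradient of $E_{\lambda_1(B)}(\cdot\,;B)$ is $(\nabla\eta(U)-\nabla\eta(B))(DF(U)-\lambda_1(B))$. Since $\lambda_2-\lambda_1=2c$,
$$E_{\lambda_1(B)}(U;B)=c_BX_2^2-\tfrac G3X_1^3+O(|X_2||X|^2+|X|^4).$$
Combining this with (4.4) and $\eta(U|B)=\frac12(X_1^2+X_2^2)+O(|X|^3)$ yields
$$\kappa E_v(U;B)=\kappa c_BX_2^2+\kappa GX_1^2\big(\tfrac16X_1+\tfrac14d\big)+O(\mathcal R).$$

Put $y=\kappa X_1\in[-\frac73,\frac13]$. Adding these estimates gives
$$-\frac D\sigma\ge G\Big[\frac{3+y}6X_1^2+\frac{2+y}4X_1d+\frac16d^2\Big]+\kappa c_BX_2^2-C\mathcal R .$$
The quadratic form in brackets has discriminant $(9y^2+20y-12)/144$, which is negative on $[-\frac73,\frac13]$. The form is thus uniformly positive definite.

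By Young's inequality, there is $s_0>0$, independent of $\kappa$, such that $C\mathcal R$ can be absorbed when $s\le s_0$, $\kappa$ is large and $\kappa\sigma$ is small. Then $-D\ge c_1\sigma(|X|^2+d^2)$ with $c_1>0$. Since $|v-v_*|\le C(|X|+|d|)$, this proves (4.6) for $s\le s_0$.

For $s>s_0$ we have $-D\ge\mathcal D(U,s_0)-C\kappa\sigma$, which is bounded below by a positive constant. The speed is bounded, so (4.6) holds in this range too.

*Step 2: states outside $\Pi$.* By (4.2), uniformly on $\mathcal K$,
$$\sigma^{-1}\big(a^-\eta(U|B)-\eta(U|B^+)\big)=\kappa\eta(U|B)+X_1+O(\sigma).$$
The convex function $\kappa\eta(U|B)+X_1$ vanishes at $B\in\Pi$ and equals $\frac7{18\kappa}+O(\kappa^{-2})$ on $\partial\Pi$. So the left side is at least $\frac1{4\kappa}$ on $\mathcal K\setminus\Pi$.

Also $|a^-q(U;B)-q(U;B^+)|\le C\kappa\sigma$. For a sufficiently large $\Lambda_1>\operatorname{Lip}(F|_{\mathcal K})$, it follows that
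$$D(U,U,-\Lambda_1)\le-\sigma\quad\text{on }\mathcal K\setminus\Pi .$$
Choose $K\le c_0$ so small that $f(U,U,-\Lambda_1)=0$ there.

*Step 3: the alternatives.* Take $I_1=[-\Lambda_1-1,v_1]$, where $\lambda_1(\bar U)<v_1<\min(0,\bar u)$. We may assume $\lambda_1(U)<v_1<u$ on $\Pi$. Let $(U_-,U_+,v_0)$ be entropic, with $v_0\in I_1$.

If $U_-=U_+=U$, then $f(U,U,v)=0$ for $v=\lambda_1(U)$ when $U\in\Pi$, and for $v=-\Lambda_1$ otherwise. One of (a), (b), (c) holds, according to the sign of $v-v_0$.

If $U_-\ne U_+$, then $v_0>-\Lambda_1$. When $U_-\notin\Pi$, (b) holds. When $U_-\in\Pi$, the mass flux $\rho_-(u_--v_0)$ is positive. Hence $U_+$ is not vacuum, and $U_+=S(U_-,s)$ for some $s$. The entropy inequality and (4.5) force $s>0$. Thus $v_0<\lambda_1(U_-)<v_1$, and (a) holds by (4.6). ∎

## 5. Proof of Theorem 2

By Theorem 1, it suffices to consider a dissipative solution $U$ with $L^1$ traces. As in [CKV, CFK], we compare $U$ with a shifted front-tracking function $W$. We then compare $W$ with $V$ by the semigroup error formula of [B].

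For $U\in\mathcal K$ and $B$ near $\bar U$, Taylor's formula and compactness give
$$C^{-1}|U-B|^2\le\eta(U|B)\le C|U-B|^2,\qquad|q(U;B)|\le\Lambda\,\eta(U|B).\tag{5.1}$$
Enlarge $\Lambda$ so that it exceeds the propagation speed in (S) and $I_1\cup I_2\subset(-\Lambda,\Lambda)$. Put $\ell(t)=R+\Lambda(\tau-t)$.

We may assume that $V_0=\bar U$ for $x>\ell(0)$ and $\beta=b(\bar U)$ for $t>\tau$. Fix $\nu>0$. Choose step functions $W_0,\beta^\nu$ with the same two properties, satisfying (1.5) with $C\varepsilon$ in place of $\varepsilon$, and such that
$$\|W_0-V_0\|_{L^1}\le\nu,\qquad\|\beta^\nu-\beta\|_{L^\infty}\le\nu .$$

**Step 1: construction of $W$.** Solve the Riemann problems at the jumps of $W_0$. At the boundary, insert the 2-wave whose left state satisfies $b=\beta^\nu$.

Each shock, and each rarefaction of strength at most $2\nu$, becomes one front. A rarefaction of strength $\sigma>2\nu$ is split into $\lceil\sigma/\nu\rceil$ equal fronts. Let front $\alpha$ have position $x_\alpha$, strength $\sigma_\alpha$ and nominal speed $v_\alpha$. Let $D_\alpha(t)$ be its function $D$, evaluated at the traces of $U$ and at $\dot x_\alpha$. Define
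$$e_\alpha=\big(\mathbf 1_{x_\alpha<\ell}\,D_\alpha+K\sigma_\alpha(\dot x_\alpha-v_\alpha)^2\big)_+ .$$

Rarefaction fronts move at their nominal speed, so $e_\alpha\le C\nu\sigma_\alpha$ by Lemma 4.2. Shocks in $\{x\ge\ell\}$ also move at their nominal speed, so $e_\alpha=0$. No front re-enters $\{x<\ell\}$.

Shocks in $\{x<\ell\}$ follow curves given by Lemmas 3.1 and 4.3, so that $\int e_\alpha\,dt$ is as small as we wish. To apply Lemma 3.1, extend $U$ by $\bar U$ to $x<0$. The hypotheses are preserved, because an $I_i$-curve meets $x=0$ at most once.

Continue until the first *event*, meaning a collision of fronts, a collision with the boundary, or a jump of $\beta^\nu$. We can arrange that events occur one at a time. Label the positions $0=x_0<x_1<\cdots$. If the first event would involve $x_k(t')=x_{k+1}(t')$, choose one such $k$ and replace $x_{k+1}(t)$ by
$$x_{k+1}(t)-\vartheta\,(t-t'+\vartheta)_+ .$$
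For small $\vartheta>0$, the first event now occurs before $t'$ and consists of this collision only. The added cost is $O(\vartheta)$. Speeds remain in $(-\Lambda,\Lambda)$, 1-fronts still move left, and 2-fronts still move right.

At the event, solve the new interior or boundary Riemann problem and restart the procedure. Allowing a tolerance $2^{-n}\nu$ at the $n$th stage, and using the variation bound of Step 2, we obtain
$$\int_0^\tau\sum_\alpha e_\alpha\,dt\le C\nu(1+\tau).\tag{5.2}$$

**Step 2: the construction reaches time $\tau$.** Define the *size* of an event as $\sigma\sigma'$ for an interior collision, $\sigma$ for a boundary collision, and $|\Delta\beta^\nu|$ for a jump of the datum.

Colliding fronts are approaching in Glimm's sense. At an interior collision, the outgoing signed strength in each family differs from the sum of the incoming ones by at most $C$ times the size. At a boundary event, the outgoing strength is at most $C$ times the size. Put
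$$\Upsilon=K_1\Big(\sum_{\text{1-fronts}}\sigma_\alpha+TV(\beta^\nu;(t,\infty))\Big)+\sum_{\text{2-fronts}}\sigma_\alpha+K_2\sum_{\text{approaching}}\sigma_\alpha\sigma_{\alpha'} .$$
The change of $\Upsilon$, divided by the size of the event, is at most
$$\begin{cases}CK_1-K_2+CK_2\Upsilon&\text{in the interior},\\ C-K_1+CK_2\Upsilon&\text{at the boundary}.\end{cases}$$
Choose $K_1$ large, then $K_2$ large, then $\varepsilon$ small. Then $\Upsilon\le C\varepsilon$, and $\Upsilon$ drops at each event by at least its size. In particular, $W$ has variation $O(\varepsilon)$ and stays near $\bar U$.

Let $Z=\sum(\sigma_\alpha-\nu)_+$, summed over rarefaction fronts. A collision involves at most one incoming rarefaction front of each family. So, before splitting, an event raises $Z$ by at most $C$ times its size. Each splitting lowers $Z$ by at least $\nu$. Hence only finitely many splittings occur.

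Suppose that events accumulate at some $t^*\le\tau$. After the last splitting and the last jump of $\beta^\nu$ before $t^*$, the number of fronts is nonincreasing, and hence eventually constant. From then on, each interior collision emits a 1-front on the left and a 2-front on the right, and each boundary collision emits a 2-front.

Take a maximal block $k,\dots,l$ of consecutive indices $i$ for which $x_i$ and $x_{i+1}$ collide infinitely often. The positions are Lipschitz, so $x_{l+1}-x_k\to0$ as $t\uparrow t^*$. By maximality, $x_{l+1}$ is eventually always a 2-front, while $x_k$ is the boundary or eventually always a 1-front. Their distance is then strictly increasing, a contradiction. So there are finitely many events in $[0,\tau]$.

**Step 3: comparison of $U$ and $W$.** Define
$$a(t,x)=e^{K_3\Upsilon(t)}\prod_{\text{1-shocks},\ x_\alpha>x}(1+\kappa\sigma_\alpha)\prod_{\text{2-shocks},\ x_\alpha<x}(1+\kappa\sigma_\alpha).$$
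At an event, the logarithm of the two products increases by at most $C\kappa$ times the size, for a.e. $x$. For $K_3$ large, $a$ therefore does not increase at events. For $\varepsilon$ small, $1\le a\le2$. The one-sided values of $a$ at front $\alpha$ are $\hat a_\alpha a^\pm$, with $1\le\hat a_\alpha\le2$.

Away from the fronts, $W$ is locally constant and $a$ is locally a nonincreasing function of $t$ alone. Using the energy inequality there, and the $L^1$ traces on the fronts, we get
$$\partial_t\big(a\,\eta(U|W)\big)+\partial_x\big(a\,q(U;W)\big)\le\sum_\alpha\hat a_\alpha D_\alpha\,\delta_{x=x_\alpha(t)}.\tag{5.3}$$
The finitely many points where fronts start, end or restart contribute nothing, since the field is bounded.

Integrate (5.3) over $\{0<t<t',\ 0<x<\ell(t)\}$. The term on $x=\ell(t)$ has the favourable sign by (5.1).

On $x=0$, the state $W(t,0+)$ is within $C\nu$ of a subsonic state $B$ with $b(B)=\beta(t)$. The function $q(U;B)$ is Lipschitz in $U\in\mathcal K$ and in $B$ near $\bar U$. So Lemma 4.1 gives
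$$q\big(U(t,0+);W(t,0+)\big)\le C\operatorname{dist}\big(U(t,0+),\mathcal B(\beta(t))\big)+C\nu .$$
On the fronts,
$$\mathbf 1_{x_\alpha<\ell}\,\hat a_\alpha D_\alpha\le2e_\alpha-K\sigma_\alpha(\dot x_\alpha-v_\alpha)^2 .$$
Put $\delta_\nu^2=\delta^2+\nu(1+\tau)$. By (5.1) and (5.2), for a.e. $t'<\tau$,
$$\|U(t')-W(t')\|^2_{L^2(0,R)}+\int_0^{t'}\sum_\alpha\sigma_\alpha(\dot x_\alpha-v_\alpha)^2\,dt\le C\delta_\nu^2.\tag{5.4}$$

**Step 4: comparison of $W$ and $V$.** By the short-time description in (S), for a.e. $t$,
$$\limsup_{r\downarrow0}\frac1r\big\|W(t+r)-P^{\beta^\nu}_{t,t+r}W(t)\big\|_{L^1}\le C\sum_\alpha\sigma_\alpha\big(|\dot x_\alpha-v_\alpha|+\nu\big).$$
The curve $t\mapsto P^{\beta^\nu}_{t,t'}W(t)$ is Lipschitz in $L^1$. By (S), its speed is at most $C$ times the left side. Integrate over $[0,t']$ and use the Lipschitz dependence on the data. Cauchy–Schwarz and (5.4) then give
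$$\|W(t')-V(t')\|_{L^1}\le C\nu(1+\tau)+C\int_0^{t'}\sum_\alpha\sigma_\alpha|\dot x_\alpha-v_\alpha|\,dt\le C\nu(1+\tau)+C\sqrt\tau\,\delta_\nu.\tag{5.5}$$

**Step 5: conclusion.** Combine (5.4) and (5.5), using
$$\|U-W\|_{L^1(0,R)}\le\sqrt R\,\|U-W\|_{L^2(0,R)},\qquad\|W-V\|_{L^2}^2\le C\|W-V\|_{L^1}.$$
Let $\nu\to0$ along a sequence. This bounds $U(t')-V(t')$ by the right-hand sides in Theorem 2, for a.e. $t'<\tau$. Weak continuity in time and lower semicontinuity of the norms give the same bounds at $t'=\tau$.

On $\mathbb R$, a Galilean transformation reduces to $\bar u=0$. The same proof then applies on $\{|x|<\ell(t)\}$, with all boundary terms and boundary events omitted. ∎
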